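# Finite-time non-uniqueness of bubbling for wave maps into the round sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth wave maps from $\mathbb R^{1+2}$ to the round sphere $S^2$ that blow up in finite time and have no unique bubble. They are constant outside a disc, and their energy is arbitrarily close to that of the ground state. More generally, the scale and orientation of the bubble can be prescribed to follow any smooth curve that is flat at the blow-up time and has monotone modulus. For real-analytic metrics on $S^4$ arbitrarily close to the round one, a single singularity has a continuum of bubbles that are inequivalent under all symmetries of the domain and the target. For $S^2\times S^2$, the number and the order of the bubbles depend on the sequence of times. The proof prescribes the solution on the axis of symmetry and solves the equation in the radial direction.

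## 1. Introduction

We consider wave maps $U$ from $\mathbb R^{1+2}$ to a compact Riemannian manifold $(\mathcal N,g)$, with conserved energy
$$E(U)=\frac12\int_{\mathbb R^2}\big(|U_t|_g^2+|\nabla U|_g^2\big)\,dx .$$
Our solutions are smooth for $0<t\le T$ and blow up at $x=0$ as $t\downarrow0$. Replacing $t$ by $T-t$ gives forward blow-up from smooth data.

A *bubble* of $U$ is a nonconstant harmonic map $\omega$ such that $U(t_m,\lambda_m\,\cdot)\to\omega$ locally uniformly on $\mathbb R^2\setminus\{0\}$, for some $t_m\downarrow0$ and $\lambda_m=o(t_m)$. Following [EM, Definition 1.6], $U$ *has a unique bubble* if $U(t,\lambda(t)\,\cdot)$ converges in this sense to a nonconstant harmonic map as $t\downarrow 0$, for some continuous $\lambda(t)=o(t)$.

### 1.1 Previous results

Bubbling along a sequence of times was proved by Sterbenz and Tataru [ST], and refined for sphere targets by Grinis [G]. For corotational maps into $S^2$ the bubbles do not depend on the sequence [DKMM, JL]. For maps into $S^2$ with energy just above the ground state, the concentrating part approaches the family of degree-one solitons [DJKM].

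The best non-uniqueness theorem for wave maps that I know of is due to Engelstein and Mendelson [EM, Theorem 1.7]. It adapts Topping's winding example for the heat flow [T]. They construct a warped product $\mathbb T^2\times_fS^2$ and smooth quasi-equivariant data, with energy just above the least energy of a nonconstant quasi-equivariant harmonic sphere, whose solution has no unique bubble. Their mechanism uses a warping function that is smooth but not analytic. They leave open whether the bubbling occurs in finite or infinite time.

Several related results concern other settings.

- Chen, Holmer and Shen [CHS] recently disproved fixed-profile soliton resolution for the focusing quintic wave equation, at infinite time.
- Pillai [Pi] constructed global corotational wave maps with oscillating scale. Pairing one with a static soliton suggests an infinite-time analogue of the first assertion of Theorem 1(c) below.
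- Perelman [Pe] constructed rotating blow-up for Schrödinger maps.

For degree-one corotational wave maps, the known finite-time rates include the stable rate [RR] and the quantized rates [J], both from smooth data. Power rates with limited regularity were obtained in [KST], and rates $t^{\nu+1}/|\log t|$ with prescribed radiation in [JLR]. All these scales are bounded below by a power of $t$.

### 1.2 New results

Identify $\mathbb R^2$ with $\mathbb C$ and write $x=re^{i\theta}$. Write points of $S^{2n}\subset\mathbb C^n\times\mathbb R$ as $(v,h)$, and set $P=(0,-1)$. The circle acts by $e^{i\theta}(v,h)=(e^{i\theta}v,h)$, and diagonally on products. A map is *equivariant* if $U(t,e^{i\theta}x)=e^{i\theta}U(t,x)$. This is a case of the quasi-equivariance of [EM].

For $(x,a)\in(\mathbb C\times\mathbb C^n)\setminus\{0\}$ put
$$Q_a(x)=\Phi(x,a)=\Big(\frac{2xa}{|x|^2+|a|^2},\ \frac{|a|^2-|x|^2}{|x|^2+|a|^2}\Big).$$
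For $a\ne0$ this is a harmonic map into the round sphere, with scale $|a|$ and orientation $a/|a|$. Its energy is $4\pi$, the least energy of a nonconstant harmonic sphere. For $\lambda>0$ we have $Q_a(\lambda x)=Q_{a/\lambda}(x)$.

Call two bubbles *congruent* if an isometry of the target maps the closure of one image onto the closure of the other. Non-congruent bubbles cannot be related by any combination of target isometries and reparametrizations of the domain, including Lorentz and Möbius transformations.

**Theorem 1.** *Let $\eta>0$. In each case below there is a smooth equivariant wave map $U:(0,T]\times\mathbb R^2\to\mathcal N$, constant outside a fixed disc, which blows up at $t=0$ and has the stated properties.*

**(a)** *$\mathcal N$ is the round $S^2$, $E(U)<4\pi+\eta$, every $Q_a$ with $a\neq0$ is a bubble, and $U$ has no unique bubble.*

*More generally, let $\mathcal N$ be the round $S^{2n}$, and let $\mathcal K$ be any nonempty compact connected subset of the unit sphere of $\mathbb C^n$. One can arrange that $E(U)<4\pi+\eta$ and that the set of bubbles is exactly $\{Q_{c\zeta}:c>0,\ \zeta\in\mathcal K\}$. There is no unique bubble unless $\mathcal K$ is a point.*

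**(b)** *$\mathcal N$ is $S^4$ with the real-analytic metric*
$$g_\kappa=g_0+\kappa\,|v_1|^4\,|v_1dv_2-v_2dv_1|^2,$$
*where $g_0$ is the round metric and $\kappa>0$ is arbitrary. Here $E(U)<4\pi+\eta$, every bubble has energy $4\pi$, and there is a continuum of pairwise non-congruent bubbles.*

**(c)** *$\mathcal N=S^2\times S^2$ with the standard metric, and $E(U)<8\pi+\eta$. For each $c>0$ there is a sequence of times along which all the concentrating energy forms the single bubble $(Q_1,Q_c)$. Along another sequence it forms two bubbles at separated scales, the inner one in the first factor and the outer one in the second. Along a further sequence this order is reversed.*

Part (a) strengthens the main theorem of [EM] in two ways. The blow-up time is finite, and the specially constructed non-analytic target is replaced by the round sphere. The same solutions exist in every target containing a totally geodesic round two-sphere. This includes $S^d$ for $d\ge2$ and $\mathbb{CP}^d$. It also includes $\mathbb T^2\times_fS^2$ for *every* positive warping function $f$, since the fibre over a minimum point of $f$ is totally geodesic. In particular it includes the target of [EM].

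Part (b) shows that for analytic targets uniqueness is not restored by allowing all symmetries. Part (c) realizes, in finite time, the possibility raised in [EM, §1.1] that bubbles "switch places".

Theorem 1 follows from a general existence theorem. To state it, use the stereographic coordinate $W=v/(1-h)\in\mathbb C^n$. Let $X=W$ and $iX=iW$ be the dilation and rotation vector fields. A smooth metric $g$ on $S^{2n}$ is *adapted* if it is invariant under the circle action and
$$|X|_g=|iX|_g,\qquad X=\operatorname{grad}_gH\quad\text{for some }H\in C^\infty(S^{2n}).$$
The round metric is adapted, with $H=h$. So is every metric $e^{2u(h)}g_0$ with $u$ smooth. So is $g_\kappa$, because $v_1dv_2-v_2dv_1$ annihilates $X$ and $iX$. We show in Section 2 that for an adapted metric each $Q_a$, $a\ne0$, is harmonic with energy
$$E_g=2\pi\big(H(-P)-H(P)\big).$$

A smooth curve $z:(0,1]\to\mathbb C^n\setminus\{0\}$ is *admissible* if $z(t)\to0$ as $t\downarrow0$ and
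$$|z^{(j)}(t)|\le C_{j,\epsilon}\,|z(t)|^{1-\epsilon}\qquad\text{for all }j\ge1\text{ and }0<\epsilon<1.\tag{1}$$
All derivatives of such a curve tend to zero as $t\downarrow0$. Hence it extends smoothly by $0$ to $t\le0$, and $|z(t)|=O(t^q)$ for every $q$. An example is $z(t)=e^{-1/t}e^{i/t}$.

**Theorem 2.** *Let $g$ be adapted, let $z$ be admissible, and let $\eta>0$. There are $T>0$ and an equivariant wave map $U$ into $(S^{2n},g)$, smooth on $([0,T]\times\mathbb R^2)\setminus\{(0,0)\}$, with the following properties.*

**(i)** *$U=P$ for $|x|\ge\eta$, and $E(U)<E_g+\eta$ for $0<t\le T$.*

**(ii)** *On $(0,T]\times\mathbb R^2$,*
$$|U-Q_{z(t)}|\le C|x|,\qquad|\nabla_{t,x}(U-Q_{z(t)})|\le C,\qquad\nabla U(t,0)=\nabla Q_{z(t)}(0).$$

**(iii)** *The data $(U_0^*,U_1^*)=(U,U_t)|_{t=0}$ extend smoothly to $\mathbb R^2$, and as $t\downarrow0$,*
$$\|\nabla(U(t)-Q_{z(t)}-U_0^*)\|_{L^2}+\|U_t(t)-U_1^*\|_{L^2}\to0 .$$

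The class of admissible curves is large.

**Lemma 3.** **(a)** *Suppose $z\in C^\infty([0,1];\mathbb C^n)$ vanishes to infinite order at $0$, and $|z|$ is positive and nondecreasing on $(0,1]$. Then $z$ is admissible.*

**(b)** *Let $\zeta:(0,1]\to\mathbb C^n$ be any smooth curve with $|\zeta|=1$, and let $\mu:(0,1]\to(0,\infty)$ be continuous. There is an admissible $z$ with $z/|z|=\zeta$ and $|z|\le\mu$.*

Thus every smooth history of orientations occurs. For the round metric, (ii) gives $|\nabla U(t,0)|=2\sqrt2/|z(t)|$, so blow-up from smooth data can also be faster than any prescribed rate.

**Method.** We write $W=Z(t,r)/\bar x$, a substitution used in the numerical work of Linhart and Sadun [LS]. We prescribe $Z(t,0)=z(t)$ and treat $r$ as the evolution variable. Such sidewise energy estimates are classical in the control of one-dimensional waves; see [Z]. The new ingredient is a hierarchy of weights that makes them uniform as the bubble collapses.

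The proof uses only standard tools: local existence, continuation and finite propagation speed for smooth semilinear wave equations (see [SS]), interior elliptic regularity, and the Landau–Kolmogorov inequality.

## 2. The reduced equation

Regard $\mathbb C^n$ as $\mathbb R^{2n}$, with Euclidean inner product $\langle\cdot,\cdot\rangle$. Write
$$g=\frac{4\langle A(W)\,dW,dW\rangle}{(1+|W|^2)^2},\qquad G(r,Z)=A(Z/r),\qquad D=r^2+|Z|^2,$$
where $A$ is symmetric and positive definite. For the round metric, $G=I$.

The matrix $G$ extends smoothly to all $(r,Z)\in(\mathbb R\times\mathbb C^n)\setminus\{0\}$ and remains positive definite. Indeed, let $\tilde A$ be the analogue of $A$ in the chart $W/|W|^2$, and let $R_Z$ be the reflection in the real hyperplane $Z^\perp$. For $Z\ne0$, the change of chart gives
$$G(r,Z)=R_Z\,\tilde A\big(rZ/|Z|^2\big)\,R_Z .$$
Clearly $G$ is homogeneous of degree $0$. Circle invariance gives $A(-W)=A(W)$, so $G$ is even in $r$ and even in $Z$.

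Consider an equivariant map given in the chart by $e^{i\theta}W(t,r)$, for $r>0$. Since $g$ is adapted, its action density satisfies the Bogomolny identity
$$r\Big(|W_t|_g^2-|W_r|_g^2-\frac{|iX|_g^2}{r^2}\Big)=r\Big(|W_t|_g^2-\Big|W_r+\frac Wr\Big|_g^2\Big)+2\partial_r\big(H(W)\big).\tag{2}$$
Put $W=Z/r$ and $M=D^{-2}G$. Up to the total derivative, (2) equals
$$4r^3\big(\langle MZ_t,Z_t\rangle-\langle MZ_r,Z_r\rangle\big).$$

The tension field of an equivariant map is equivariant. It therefore vanishes if and only if the action is stationary under equivariant variations. Hence $\Phi(x,Z(t,|x|))$ is a wave map for $r>0$ if and only if
$$Z_{rr}+\frac3rZ_r-Z_{tt}=rN(r,Z)Z_r+\Gamma(r,Z)[Z_t,Z_t]-\Gamma(r,Z)[Z_r,Z_r].\tag{3}$$
Here $\Gamma(r,\cdot)$ denotes the Christoffel symbols of the metric $M(r,\cdot)$, and
$$N=-\frac1rM^{-1}\partial_rM=\frac4D\,I-G^{-1}\frac{\partial_rG}{r}.$$
For the round $S^2$, equation (3) is
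$$Z_{rr}+\frac3rZ_r-Z_{tt}=\frac{4rZ_r+2\bar Z\,(Z_r^2-Z_t^2)}{r^2+|Z|^2}.$$
Constants solve (3), so each $Q_a$ is harmonic. Integrating (2) shows that its energy is $E_g$ for $a\ne0$.

We need two facts about the coefficients. First, $N$ and $\Gamma$ are smooth away from $(r,Z)=0$, even in $r$, and homogeneous of degrees $-2$ and $-1$. Thus
$$|\partial_Z^lN|\le C_l\,|(r,Z)|^{-2-l},\qquad|\partial_Z^l\Gamma|\le C_l\,|(r,Z)|^{-1-l}.\tag{4}$$

Second, $r^{-1}\partial_rG$ is smooth away from the origin, homogeneous of degree $-2$, even in $Z$, and zero at $Z=0$. It is therefore $O(|Z|^2/D^2)$. Since $3/r\ge3r/D$, there is $L\ge0$ such that the matrix $b(r,Z)=-\frac3rI+rN(r,Z)$ satisfies
$$\langle b(r,Z)\xi,\xi\rangle\le\Big(\frac rD+L\frac{r|Z|^2}{D^2}\Big)|\xi|^2\qquad(r>0).\tag{5}$$
For the round metric one can take $L=0$.

## 3. Solving outward from the axis

Let $z$ be admissible and extend it by zero to $t\le0$. Replace it by $z\circ\tau$, where $\tau:\mathbb R\to(-\infty,1]$ is smooth and nondecreasing, equals $t$ for $t\le\frac12$, and is constant for $t\ge1$. This does not change $z$ on $(0,\frac12]$. Now (1) holds on $\mathbb R$, $z'$ is supported in $[0,1]$, and $z(t)\neq0$ exactly when $t>0$.

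Set
$$\sigma(t,r)=\big(r^2+|z(t)|^2\big)^{1/2},\qquad\partial Y=(Y_t,Y_r).$$
For $0<r\le1$ we have
$$r\le\sigma\le C,\qquad|\sigma_t|\le|z'|,\qquad|z^{(j)}|\le C_{j,\epsilon}\,\sigma^{1-\epsilon}\,\mathbf 1_{[0,1]}(t)\quad(j\ge1).\tag{6}$$

**Proposition 4.** *There are $r_0\in(0,1]$ and a smooth solution $Z=z+Y$ of (3) on $\mathbb R\times(0,r_0)$ with the following properties.*

**(a)** *For every $j\ge0$,*
$$|Y|\le\sigma/2,\qquad|\partial_t^j\partial Y|\le C_j\sigma,\qquad|\partial_t^jY|\le C_jr\sigma .$$

**(b)** *At $t=0$, the function $Z$ and all its derivatives are $O(r^q)$ as $r\to0$, for every $q$.*

**(c)** *With $Z(t,0)=z(t)$, the function $Z(t,|x|)$ is smooth on $\{t>0,\ |x|<r_0\}$.*

**Proof.**

*Step 1: approximate problems.* The equation for $Y$ is
$$Y_{rr}-Y_{tt}=b(r,Z)Y_r+\Gamma(r,Z)[Z_t,Z_t]-\Gamma(r,Z)[Y_r,Y_r]+z'',\qquad Z=z+Y.\tag{7}$$
For small $\delta>0$, solve (7) for $r\ge\delta$ with $Y=Y_r=0$ at $r=\delta$.

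This is a semilinear wave equation with evolution variable $r$ and one space variable $t$. Its right side is a smooth function of $(t,r,Y,\partial Y)$ for $r\ge\delta$, and vanishes when $(Y,\partial Y)=0$ and $t\notin(0,1)$. So there is a unique smooth local solution, supported in
$$-(r-\delta)\le t\le1+(r-\delta).\tag{8}$$
It can be continued as long as $Y$ and $\partial Y$ stay bounded. We work in $r\le1$, and all constants below are independent of $\delta$.

For $k\ge0$ define
$$\epsilon_k=2^{-k-2},\qquad p_k=1+2\epsilon_k,\qquad w_k=\sigma^{-2p_k}e^{-Lr^2/\sigma^2},$$
$$I_k(r)=\int_{\mathbb R}w_k\,|\partial_t^k\partial Y|^2\,dt,\qquad S_k=1+\sum_{j=0}^kI_j .$$
The weight $w_k$ is comparable to $\sigma^{-2p_k}$, and $S_k(\delta)=1$. The exponents satisfy
$$p_j-p_k\ge2\epsilon_k\qquad(j<k).\tag{9}$$

*Step 2: pointwise bounds.* Let $f=\sigma^{-1}\partial_t^j\partial Y$. By (6), $|\sigma_t|\sigma^{-2}\le C\sigma^{-p_j}$. Hence
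$$|f|+|f_t|\le C\sigma^{-p_j}|\partial_t^j\partial Y|+C\sigma^{-p_{j+1}}|\partial_t^{j+1}\partial Y| .$$
The embedding $H^1(\mathbb R)\subset L^\infty(\mathbb R)$ gives
$$|\partial_t^j\partial Y(t,r)|\le C_j\,S_{j+1}(r)^{1/2}\,\sigma(t,r).\tag{10}$$

*Step 3: the main estimate.* Fix $k\ge0$. Suppose that on $\mathbb R\times[\delta,r_1]$,
$$|Y|\le\sigma/2,\qquad|\partial_t^j\partial Y|\le B\sigma\quad(0\le j\le k/2).\tag{11}$$
We claim that on $[\delta,r_1]$,
$$S_k'\le C(k,B)\,r^{-1+\epsilon_k}S_k.\tag{12}$$

Since $\sigma$ increases with $r$, integrating the bound on $Y_r$ gives $|Y|\le Br\sigma$. Also $|(r,z+sY)|\ge\sigma/2$ for $0\le s\le1$. So along this segment (4) holds with $\sigma$ in place of $|(r,Z)|$.

Let $\phi=\partial_t^kY$. Differentiating (7) gives
$$\phi_{rr}-\phi_{tt}=b(r,z)\phi_r+F_k .$$
The coefficient $-3/r$ commutes with $\partial_t$. So $F_k$ is a linear combination of terms of four kinds.

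1. The term $z^{(k+2)}$. It is bounded by $C\sigma^{1-\epsilon_k}\mathbf 1_{[0,1]}$.

2. The term $r\big(N(r,Z)-N(r,z)\big)\phi_r$. It is bounded by $Cr\sigma^{-3}|Y||\phi_r|\le C|\phi_r|$.

3. The terms
$$r\,(\partial_Z^lN)[\partial_t^{a_1}Z_t,\dots,\partial_t^{a_l}Z_t]\,\partial_t^{a_0}Y_r,\qquad1\le l\le k,\quad\textstyle\sum a_i=k-l .$$

4. The terms in which $\partial_Z^l\Gamma$ is applied to $l+2$ factors of the form $\partial_t^{a_i}Z_t$ or $\partial_t^{a_i}Y_r$, where $0\le l\le k$ and $\sum a_i=k-l$.

In terms of kinds 3 and 4, substitute $Z_t=z'+Y_t$ and expand. In each resulting product that contains a factor $\partial_t^a\partial Y$, single out one such factor with the largest $a$. Every other factor of this form has $a\le k/2$. Put $\nu=\epsilon_k/(k+2)$. By (6) and (11), each factor that is not singled out is $O(\sigma^{1-\nu})$.

By (4), a term of kind 3 is therefore bounded by
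$$C\sigma^{-1-l}\sigma^{l(1-\nu)}\sum_{j<k}|\partial_t^j\partial Y|\le C\sigma^{-1-\epsilon_k}\sum_{j<k}|\partial_t^j\partial Y| .$$
A term of kind 4 is bounded by
$$C\sigma^{-(l+1)\nu}\sum_{j\le k}|\partial_t^j\partial Y|+C\sigma^{1-(l+2)\nu}\mathbf 1_{[0,1]},$$
where the last summand accounts for the product whose factors are all derivatives of $z$. Altogether,
$$|F_k|\le C\sigma^{-\epsilon_k}\Big(\sigma\mathbf 1_{[0,1]}+|\partial_t^k\partial Y|+\sigma^{-1}\sum_{j<k}|\partial_t^j\partial Y|\Big).$$
Multiply by $\sigma^{-p_k}$, and use (9) and $\epsilon_k\le\frac14$. This gives
$$\sigma^{-p_k}|F_k|\le C\sigma^{-1+\epsilon_k}\Big(\mathbf 1_{[0,1]}+\sum_{j\le k}\sigma^{-p_j}|\partial_t^j\partial Y|\Big).$$
Since $\sigma\ge r$, it follows that
$$\|w_k^{1/2}F_k\|_{L^2(dt)}\le Cr^{-1+\epsilon_k}S_k^{1/2}.\tag{13}$$

Now differentiate $I_k$ and integrate by parts in $t$:
$$I_k'=\int\Big(\partial_rw_k\,|\partial\phi|^2+2w_k\langle b(r,z)\phi_r,\phi_r\rangle\Big)dt-2\int\partial_tw_k\,\langle\phi_t,\phi_r\rangle\,dt+2\int w_k\langle F_k,\phi_r\rangle\,dt .$$
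We have
$$\partial_rw_k=-2\Big(p_k\frac r{\sigma^2}+L\frac{r|z|^2}{\sigma^4}\Big)w_k .$$
By (5) and $p_k\ge1$, the first integral is nonpositive. For the second, (6) gives
$$|\partial_tw_k|\le C\sigma^{-1}|\sigma_t|\,w_k\le Cr^{-1/2}w_k .$$
The third is controlled by (13). Thus $I_k'\le Cr^{-1+\epsilon_k}S_k$. The same argument applies at each order $j\le k$, and $\epsilon_j\ge\epsilon_k$. Summing proves (12).

*Step 4: uniform bounds.* By (10), we can fix $B$ such that $S_2\le4$ implies $|\partial_t^j\partial Y|\le B\sigma$ for $j=0,1$. Choose $r_0\in(0,1]$ with
$$Br_0\le\tfrac12,\qquad C(2,B)\,r_0^{\epsilon_2}/\epsilon_2\le\log2,$$
and take $\delta<r_0$.

Suppose $S_2\le4$ on $[\delta,r_1]$, where $r_1\le r_0$. Then $|Y|\le Br\sigma\le\sigma/2$ there, so (11) holds with $k=2$. By (12) and Gronwall's inequality, $S_2\le2$ on $[\delta,r_1]$. By continuity and the continuation criterion, the solution exists on $[\delta,r_0]$ and satisfies $S_2\le2$ and $|Y|\le\sigma/2$ there.

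Now let $k\ge3$, and suppose $S_{k-1}$ is bounded on $[\delta,r_0]$ uniformly in $\delta$. Since $\lfloor k/2\rfloor+1\le k-1$, estimate (10) gives (11) with a constant depending on $k$. Then (12) bounds $S_k$ on the same interval. By induction every $S_k$ is uniformly bounded. By (10) and integration in $r$, the bounds in (a) hold on $\mathbb R\times[\delta,r_0]$, uniformly in $\delta$.

*Step 5: the limit.* Equation (7) bounds the higher $r$-derivatives in terms of those in (a), locally uniformly in $r>0$. By Arzelà–Ascoli, the solutions converge in $C^\infty_{\rm loc}(\mathbb R\times(0,r_0))$ along a sequence $\delta\to0$. The limit solves (7) and satisfies (a). By (8), $Z=0$ for $t\le-r$.

*Step 6: proof of (b).* All the functions $\partial_t^jZ$ and $\partial_t^jZ_r$ are bounded and vanish for $t\le-r$. Taylor's formula in $t$, based at $t=-r$, shows that at $t=0$ they are $O(r^q)$ for every $q$.

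Repeated use of (3) expresses any other derivative of $Z$ as a polynomial in these functions with no constant term. Since $|(r,Z)|\ge r$, its coefficients are bounded by negative powers of $r$. This proves (b).

*Step 7: proof of (c).* Regard $Z$ as a function of $(t,y)\in\mathbb R\times\mathbb R^4$, with $r=|y|$, on $\Omega=\{t>0,\ |y|<r_0\}$. By (a), each $\partial_t^jZ$ is locally Lipschitz on $\Omega$, and $(y,Z)\ne0$ there. For $y\ne0$, equation (3) reads
$$(\partial_t^2+\Delta_y)Z=2Z_{tt}+N\,(y\cdot\nabla_yZ)+\Gamma[Z_t,Z_t]-\sum_{i=1}^4\Gamma[\partial_{y_i}Z,\partial_{y_i}Z].\tag{14}$$
Since $N$ and $\Gamma$ are even in $r$, they are smooth functions of $(y,Z)\neq0$. Equation (14) holds in the sense of distributions across $y=0$, because the flux of the bounded gradient through $|y|=s$ is $O(s^3)$.

The right side of (14) and all its $t$-derivatives are locally bounded. Interior $W^{2,p}$ estimates give $\partial_t^jZ\in C^{1,1/2}_{\rm loc}(\Omega)$ for all $j$.

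Suppose that, for some $l\ge1$, every $\partial_t^jZ$ lies in $C^{l,1/2}_{\rm loc}$. Then every $t$-derivative of the right side of (14) lies in $C^{l-1,1/2}_{\rm loc}$. Schauder estimates put every $\partial_t^jZ$ in $C^{l+1,1/2}_{\rm loc}$. Thus $Z\in C^\infty(\Omega)$. Restricting $y$ to a two-plane proves (c). ∎

## 4. Proof of Theorem 2

**Construction.** Let $U^{\rm in}(t,x)=\Phi(x,Z(t,|x|))$. Since $|(x,Z)|\ge\sigma/2$, Proposition 4 shows that $U^{\rm in}$ is smooth on $\{t\ge0,\ r<r_0\}\setminus\{(0,0)\}$. It is an equivariant wave map for $r>0$, and by continuity also on the axis for $t>0$.

Let $0<5\rho<\min(r_0,\eta)$. Fix a smooth function $\chi$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Fix another, $\tilde\chi$, equal to $0$ on $[0,\frac12]$ and to $\chi$ on $[1,\infty)$. Define $(U_0^*,U_1^*)$ and $(V_0,V_1)$ to be the Cauchy data at $t=0$ of
$$\Phi\big(x,\chi(r/\rho)Z(t,r)\big)\qquad\text{and}\qquad\Phi\big(x,\tilde\chi(r/\rho)Z(t,r)\big),$$
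respectively. In the stereographic chart, the first pair is
$$x\,r^{-2}\chi(r/\rho)\,(Z,Z_t)(0,r).\tag{15}$$
It is smooth on $\mathbb R^2$ by Proposition 4(b). The second pair is smooth and equals $(P,0)$ outside an annulus.

Let $V$ be the smooth wave map with data $(V_0,V_1)$, defined on $[0,T]\times\mathbb R^2$ for some $0<T\le\rho/2$. It is equivariant by uniqueness. Finite propagation speed gives
$$V=U^{\rm in}\ \text{ for }\rho+t\le r\le3\rho-t,\qquad V=P\ \text{ for }r\ge5\rho .$$
Set $U=U^{\rm in}$ for $r\le2\rho$ and $U=V$ for $r\ge2\rho$. This is an equivariant wave map, smooth away from $(0,0)$. Its data at $t=0$ are $(U_0^*,U_1^*)$.

**Proof of (ii).** The map $\Phi$ is homogeneous of degree $0$. So its derivatives of order $l$ are $O(\sigma^{-l})$ on the segment from $(x,z)$ to $(x,z+Y)$. For $r\le2\rho$, Proposition 4(a) gives
$$|U-Q_z|\le C\sigma^{-1}|Y|\le Cr,$$
$$|\nabla_{t,x}(U-Q_z)|\le C\sigma^{-2}|Y|\,(1+|z'|)+C\sigma^{-1}|\partial Y|\le C .$$
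For $r\ge2\rho$, both $V$ and $Q_{z(t)}$ are bounded and have bounded first derivatives. The identity at $x=0$ holds because $Z(t,0)=z(t)$ and a smooth radial function has zero gradient at the origin.

We also record that, by (6),
$$|U_t|\le C\sigma^{-1}(|z'|+|Y_t|)\le Cr^{-1/2}\qquad(0<r\le2\rho).\tag{16}$$

**Proof of (iii).** As $t\downarrow0$, we have $(U,U_t)\to(U_0^*,U_1^*)$ and $Q_{z(t)}\to P$ smoothly on compact subsets of $\mathbb R^2\setminus\{0\}$. On $r\le5\rho$ the claim follows by dominated convergence, using (ii) and (16). On $r\ge5\rho$ we have $U=U_0^*=P$, and $\|\nabla Q_{z(t)}\|_{L^2(r\ge5\rho)}\to0$.

**Proof of (i).** Only the energy bound remains. Let $0<s<2\rho$. By (ii) and (16), the energies of $U(t)$ and of the static map $Q_{z(t)}$ in the disc $r<s$ differ by $O(s)$, uniformly in $t$. Let $t\to0$ and then $s\to0$. Conservation of energy on $(0,T]$ gives
$$E(U)=E_g+E(U_0^*,U_1^*).$$
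At $t=0$ we have $\sigma=r$, so $|Z|\le Cr^2$ and $|\partial Z|\le Cr$. By (15), $|\nabla U_0^*|+|U_1^*|$ is bounded independently of $\rho$ and vanishes for $r\ge4\rho$. Hence $E(U_0^*,U_1^*)\le C\rho^2$, which is less than $\eta$ for small $\rho$. ∎

## 5. Proofs of Lemma 3 and Theorem 1

**Proof of Lemma 3.** (a) Extend $z$ by zero to $t\le0$. For integers $q>j$, the Landau–Kolmogorov inequality on the half-line $(-\infty,t]$ gives
$$|z^{(j)}(t)|\le C_{j,q}\Big(\sup_{s\le t}|z(s)|\Big)^{1-j/q}\Big(\sup_{s\le1}|z^{(q)}(s)|\Big)^{j/q}.$$
The first supremum equals $|z(t)|$. Taking $q\ge j/\epsilon$ proves (1).

(b) Let $\psi:\mathbb R\to[0,1]$ be smooth and nondecreasing, with $\psi(s)>0$ exactly when $s>1$. For $m\ge1$, the function $\psi(2^mt)\zeta(t)$ is smooth on $[0,1]$ and vanishes near $0$. Choose $c_m>0$ such that
$$c_m\|\psi(2^m\cdot)\,\zeta\|_{C^m[0,1]}\le2^{-m},\qquad c_m\le2^{-m}\min_{[2^{-m},1]}\mu .$$
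Then $z(t)=\sum_{m\ge1}c_m\psi(2^mt)\zeta(t)$ satisfies the hypotheses of (a), with $z/|z|=\zeta$ and $|z|\le\mu$. ∎

**The set of bubbles.** Let $U$ be given by Theorem 2, and let $\mathcal K(z)$ be the set of limit points of $z(t)/|z(t)|$ as $t\downarrow0$. By (ii), for every $\lambda>0$,
$$|U(t,\lambda y)-Q_{z(t)/\lambda}(y)|\le C\lambda|y|.\tag{17}$$

Take $t_m\to0$ and $\lambda_m\to0$. Pass to a subsequence along which $z(t_m)/|z(t_m)|\to\zeta$ and $|z(t_m)|/\lambda_m\to c\in[0,\infty]$. By (17), $U(t_m,\lambda_m\cdot)$ converges away from the origin to $P$ if $c=0$, to $-P$ if $c=\infty$, and to $Q_{c\zeta}$ otherwise. Conversely, every $c\in(0,\infty)$ and $\zeta\in\mathcal K(z)$ occur, with $\lambda_m=|z(t_m)|/c=o(t_m)$. Therefore
$$\{\text{bubbles of }U\}=\{Q_{c\zeta}:c>0,\ \zeta\in\mathcal K(z)\}.\tag{18}$$
These are also bubbles in the space-time sense of [ST]. Indeed, (ii) and $z'(t)\to0$ give $U(t_m+\lambda_ms,\lambda_my)\to Q_{c\zeta}(y)$ in $C^1_{\rm loc}(\mathbb R^{1+2})$.

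Suppose $U$ has a unique bubble $\omega$. Applying the argument above with $\lambda_m=\lambda(t_m)$ shows that for every $\zeta\in\mathcal K(z)$ there is $c>0$ with $\omega=Q_{c\zeta}$. Since $a\mapsto Q_a$ is injective, $\mathcal K(z)$ must be a single point.

**Proof of Theorem 1(a).** For $S^2$, take $z(t)=e^{-1/t}e^{i/t}$. Then $\mathcal K(z)$ is the whole unit circle.

For general $\mathcal K$, the open $1/m$-neighbourhood of $\mathcal K$ in the unit sphere is connected, hence path connected. On $[\frac1{m+1},\frac1m]$, let $\zeta$ trace a smooth loop in this neighbourhood that passes within $1/m$ of every point of $\mathcal K$. Base all the loops at one point of $\mathcal K$, and make them constant near their endpoints. Then $\zeta$ is smooth on $(0,1]$ and its limit set is $\mathcal K$. Apply Lemma 3(b), Theorem 2 and (18).

**Proof of Theorem 1(b).** The metric $g_\kappa$ is adapted with $H=h$, so $E_{g_\kappa}=4\pi$. As in (a), choose $z$ so that $\mathcal K(z)$ is the whole unit sphere $S^3\subset\mathbb C^2$. Then every $Q_\zeta$, $\zeta\in S^3$, is a bubble. The closure of its image is
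$$\Sigma_\zeta=\{(v,h)\in S^4:v\in\mathbb C\zeta\}.$$

Let $\Theta(\zeta)$ be the maximum of $|\sec_{g_\kappa}(\Pi)-1|$ over all two-planes $\Pi\subset T_pS^4$ with $p\in\Sigma_\zeta$. The function $\Theta$ is continuous, and it takes equal values on congruent bubbles. The tensor $g_\kappa-g_0$ vanishes to fourth order along $\{v_1=0\}$, so $\Theta(0,1)=0$.

The spheres $\Sigma_\zeta$ cover $S^4$. If $\Theta$ vanished identically, $g_\kappa$ would have constant curvature $1$, and so would be isometric to $g_0$. This is impossible: $g_\kappa\ge g_0$ and $g_\kappa\ne g_0$, so $g_\kappa$ has strictly larger volume. Thus $\Theta(S^3)$ is a nondegenerate interval, which gives a continuum of pairwise non-congruent bubbles.

**Proof of Theorem 1(c).** Let
$$z_1(t)=e^{-1/t},\qquad z_2(t)=z_1(t)\exp\big(t^{-1/2}\sin(1/t)\big).$$
Each curve satisfies $|z_i|\le Ce^{-1/(2t)}$ and $|z_i^{(j)}|\le C_jt^{-3j}|z_i|$, so each is admissible. Let $U^1$ and $U^2$ be the corresponding wave maps into the round $S^2$, with energies below $4\pi+\eta/2$, restricted to a common time interval. Then $U=(U^1,U^2)$ is a wave map into $S^2\times S^2$. By Theorem 2(iii), its concentrating part is $(Q_{z_1(t)},Q_{z_2(t)})$, up to an error that tends to zero in the energy norm.

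Every $c\in[0,\infty]$ is the limit of $z_2/z_1$ along some sequence $t_m\downarrow0$. Applying (17) to each factor gives the following.

- If $0<c<\infty$, there is one bubble, $(Q_1,Q_c)$, at scale $z_1(t_m)$.
- If $c=\infty$, there is an inner bubble $(Q_1,-P)$ at scale $z_1(t_m)$ and an outer bubble $(P,Q_1)$ at scale $z_2(t_m)$.
- If $c=0$, there is an inner bubble $(-P,Q_1)$ at scale $z_2(t_m)$ and an outer bubble $(Q_1,P)$ at scale $z_1(t_m)$.

In each case the listed bubbles carry the entire concentrating energy $8\pi$. ∎

## 6. Remarks

1. For the round $S^2$ and real $z$, the solutions in Step 1 are real by uniqueness, so $U$ is corotational. Thus every positive nondecreasing scale that is smooth and flat at $t=0$ is the exact blow-up rate of a smooth corotational wave map with smooth radiation. For corotational maps of index $k\ge2$, Jendrej, Yin and Zhao [JYZ] proved that blow-up with smooth radiation is impossible.

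2. The targets in Theorem 1 are simply connected, so these singularities do not wind in the sense of [T, EM]. Winding is therefore not necessary for non-uniqueness. We do not decide whether the particular winding solutions of [EM] blow up in finite time.

3. The bubbles in Theorem 1(a) differ by rotations and dilations. We do not decide whether a single sequence-dependent bubble can have non-congruent limits, as in (b), when the target is exactly the round $S^2$.
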